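\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[headings]{fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\Ex}{\mathsf{E}}
\newcommand{\prob}{\mathsf{P}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}

\title[Anderson models with correlated Gaussian disorder]{Complete localization of one-dimensional Anderson models\\ with correlated Gaussian disorder}
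\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the main features of the one-dimensional Anderson model with independent disorder -- a positive Lyapunov exponent at every energy, pure point spectrum with exponentially decaying eigenfunctions, and dynamical localization -- hold for every ergodic Gaussian potential whose spectral measure dominates a positive multiple of the Lebesgue measure on some arc. The disorder may be arbitrarily weak, and its power spectrum may vanish on intervals. In particular, band-limited and stealthy Gaussian potentials produce no mobility edge, although they are determined by their values on a half-line. The proof uses Gaussian interpolation, finite-range truncation and Birkhoff sums, which also appear in \cite{GLZ26} for pinning models. The new step is to continue the interpolation to complex angles, which yields concentration and almost additivity of finite-volume determinants without conditional densities.

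\medskip
\noindent\emph{AMS subject classification (2020 MSC)}: 82B44, 47B80, 60G15, 37H15.
\end{abstract}
\maketitle

\section{Localization in the Anderson model}

\subsection{The Anderson model}
The Anderson model \cite{And58} describes a quantum particle, or a classical wave, in a disordered medium. In one dimension it is the self-adjoint operator
\begin{equation*}
(H\psi)_n=\psi_{n+1}+\psi_{n-1}+V_n\psi_n
\end{equation*}
on $\ell^2(\Z)$, where the potential $V=(V_n)_{n\in\Z}$ is a real random sequence. If the $V_n$ are independent and identically distributed (i.i.d.), any amount of disorder localizes all the states \cite{KS80,CKM87}. Correlations can change this picture. For a weak stationary potential with power spectrum $S$, Izrailev and Krokhin \cite{IK99} found that the inverse localization length at energy $2\cos k$ is, to leading order,
\begin{equation}\label{eq:IK}
\frac{S(2k)}{8\sin^2k}\,.
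\end{equation}
They proposed to create \emph{mobility edges}, separating localized from extended states, by making $S$ vanish on an interval. Such potentials are called \emph{band-limited} or \emph{stealthy}, and they have a large physics literature (see \cite{IKM12,Lug09,Van25} and references therein). In this paper we determine the spectral type of $H$ for a class of Gaussian potentials that contains these models.

\smallskip

For an energy $E\in\R$ and an interval $I=[\alpha,\beta]$ of $\Z$, the \emph{transfer matrix} is
\begin{equation*}
A_I:=T_\beta\cdots T_\alpha\quad\text{with}\quad T_j:=\begin{pmatrix}E-V_j&-1\\1&0\end{pmatrix}.
\end{equation*}
It sends $(\psi_\alpha,\psi_{\alpha-1})$ to $(\psi_{\beta+1},\psi_\beta)$ for any solution of the difference equation $H\psi=E\psi$. We write $\bbP$ and $\bbE$ for the law of the disorder and its expectation. The following hypothesis is in force in the whole paper.

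\begin{assumption}\label{ass}
The potential $V$ is a centered stationary Gaussian sequence. Its spectral measure $\sigma$, defined by $\gamma(n):=\bbE[V_0V_n]=\int_{-\pi}^{\pi}\ee^{\ii n\theta}\sigma(\dd\theta)$, has no atoms, and there are $c>0$ and a non-empty open arc on which $\sigma(\dd\theta)\ge c\,\dd\theta$.
\end{assumption}

Every non-zero summable covariance satisfies Assumption~\ref{ass}, because $\sigma$ then has a continuous density. So does fractional Gaussian noise, and so do the spectral measures
\begin{equation}\label{eq:band}
\sigma(\dd\theta)=\kappa^2\,\ind_{\{k_1<|\theta|<k_2\}}\,\dd\theta\,,\qquad \kappa>0,\quad 0\le k_1<k_2\le\pi\,,
\end{equation}
which are the rectangular power spectra of \cite{IKM12,Van25}. Unless $(k_1,k_2)=(0,\pi)$, the Szeg\H{o}--Kolmogorov formula shows that the potential \eqref{eq:band} is \emph{deterministic}: its restriction to a half-line determines it almost surely.

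The absence of atoms is equivalent to ergodicity, and it implies weak mixing \cite[\S14.2]{CFS82}. By subadditivity we can define the \emph{Lyapunov exponent}
\begin{equation*}
L(E):=\lim_{n\uparrow\infty}L_n(E)=\inf_{n\ge1}L_n(E)\ge0\,,\qquad L_n(E):=\frac1n\,\bbE\big[\log\|A_{[1,n]}\|\big]\,.
\end{equation*}

\begin{remark}
Some condition on $\sigma$ is needed for localization. If $\sigma$ consists of two atoms at $\pm\theta$, with $\theta/\pi$ irrational, then $V_n=R\cos(n\theta+\varphi)$ and $H$ is an almost Mathieu operator. The amplitude $R$ is smaller than $2$ with positive probability, and then $H$ has absolutely continuous spectrum \cite{Las93}.
\end{remark}

\subsection{Main results}
The first theorem says that the localization length is finite at every energy, including the energies at which \eqref{eq:IK} vanishes.

\begin{theorem}\label{th:pos}
The function $L$ is continuous, and $L(E)>0$ for every $E\in\R$.
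\end{theorem}

The second theorem excludes continuous spectrum, hence mobility edges, and identifies the decay rate of the eigenfunctions.

\begin{theorem}\label{th:loc}
Almost surely $H$ has pure point spectrum and every eigenfunction $\psi$, with eigenvalue $E$, satisfies
\begin{equation*}
\lim_{|n|\uparrow\infty}\frac1{|n|}\log\big(|\psi_n|+|\psi_{n+1}|\big)=-L(E)\,.
\end{equation*}
\end{theorem}

The eigenvalues of $H$ are simple. Denote by $\psi^E$ the normalized eigenfunctions and set, for a compact interval $J\subset\R$,
\begin{equation*}
Q_J(n):=\sum_{E\in J\text{ eigenvalue}}|\psi^E_0|\,|\psi^E_n|\ \ge\ \sup_{t\in\R}\big|\langle\delta_n,\ee^{-\ii tH}\ind_J(H)\delta_0\rangle\big|\,.
\end{equation*}
Let $\Gamma_n$ be the covariance matrix of $(V_1,\dots,V_n)$. The third theorem concerns dynamical localization.

\begin{theorem}\label{th:dyn}
The following properties hold for every compact interval $J\subset\R$:
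\begin{enumerate}[label=(\roman*)]
\item there exists $c>0$ such that, almost surely, $Q_J(n)\le\ee^{-c|n|}$ for all but finitely many $n$;
\item if $\|\Gamma_n\|=O(n^{1-a})$ for some $a>0$, then there exist $b,C>0$ such that $\bbE[Q_J(n)]\le C\ee^{-|n|^b}$ for all $n\in\Z$.
\end{enumerate}
\end{theorem}

The hypothesis of part (ii) holds if $\sigma$ has a bounded density, which covers \eqref{eq:band} and all summable covariances. It also holds if $\gamma$ decays like any negative power.

The three theorems rest on finite-volume estimates that do not assume $L>0$ (Proposition~\ref{prop:main} below). Their simplest consequence is a rate of convergence.

\begin{proposition}\label{prop:rate}
There exists $C>0$ such that $0\le L_n(E)-L(E)\le C(1+|E|)\,n^{-1/5}$ for all $E\in\R$ and $n\ge1$.
\end{proposition}

\begin{remark}\label{rem:background}
Except for Theorem~\ref{th:dyn}(ii), these results remain true if one adds to $V$ an independent stationary ergodic sequence with finite mean, for example a quasi-periodic one. Such a sequence is absorbed in the background $W$ of Lemma~\ref{lem:split}, and the proofs are unchanged.
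\end{remark}

\subsection{Discussion of the results}
\noindent\emph{The Anderson model with correlated disorder.}
Physicists expect that terms of higher order than \eqref{eq:IK} restore a finite, possibly very large, localization length. This is supported by perturbative and numerical computations, see \cite{Lug09} for speckle potentials and \cite{Van25} for the stealthy Gaussian model. To our knowledge there was no proof of pure point spectrum, or of the positivity of $L$ at all energies, for the deterministic potentials \eqref{eq:band} at small $\kappa$.

The closest rigorous results are of three kinds. First, Kotani theory gives $L(E)>0$ for \emph{almost every} $E$ when the potential is non-deterministic \cite{Sim83}, and Kirsch, Kotani and Simon \cite{KKS85} proved the absence of absolutely continuous spectrum for several classes of random but deterministic potentials. Such results leave room for singular continuous spectrum and for exceptional energies.

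Second, localization is known when the potential has conditional densities \cite{Sim85,vDK91,AM93}. In one dimension, Simon \cite{Sim85} obtains pure point spectrum if the law of $(V_0,V_1)$ given all the other values has an absolutely continuous component. For a Gaussian sequence this forces the inverse of the spectral density to be integrable, so that even a quadratic zero is excluded. Gaussian potentials in the continuum are treated at low energies in \cite{FLM00}.

Third, some results dispense with conditional densities. Kr\"uger \cite{Kru12} treats non-monotone potentials with exponentially decaying correlations at large disorder. At arbitrary disorder in one dimension, Avila, Damanik and Zhang \cite{ADZ} treat H\"older functions over subshifts of finite type, and Damanik, Gorodetski and Kleptsyn \cite{DGK25} treat bounded functions of finitely many consecutive i.i.d.\ variables. In the last two settings $L$ can vanish at exceptional energies. The extension to unbounded potentials and to dependence of infinite range is raised in \cite[Remark~1.3]{DGK25}. Potentials with a gap in their power spectrum lie beyond exponentially decaying dependence, because a non-zero sequence whose Fourier transform vanishes on an arc cannot decay exponentially.

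\medskip
\noindent\emph{Main ideas and related work.}
Related tools appear in the work of Giacomin, Legrand and Zamparo \cite{GLZ26} on pinning models whose Gaussian charges have a covariance operator that need not be invertible. They compare partition functions along the interpolation $\omega\cos\theta+\omega'\sin\theta$ between independent Gaussian fields, they truncate the field to one with dependence of finite range, and they control quenched quantities by Birkhoff sums, an approach they take from \cite{GZ25}. We use tools of these three kinds to study the determinant of $E-H$ on an interval. Their hypercontractivity estimate is not needed here.

The comparison lemma of \cite{GLZ26} relies on bounded logarithmic derivatives. These are not available for a determinant, which can vanish. On the other hand, a determinant is a Laurent polynomial in $\ee^{\ii\theta}$. We rotate only one block of noise, and Jensen's formula on a very wide annulus shows that few zeros lie near the unit circle. The resulting comparison lemma is used twice. At a real angle it gives concentration. At an imaginary angle the block becomes a high barrier that cuts the system in two, and this gives almost additivity, which replaces the Wegner estimate.

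Complexifying an angle goes back to Herman \cite{Her83}. Subharmonicity was used for large deviations in \cite{BG00} and for Wegner estimates in \cite{Bou09,Kru12}, and part of the randomness is also frozen in \cite{DGK25}.

\medskip
\noindent\emph{Positivity at every energy.}
If $L(E)=0$, almost additivity forces the transfer matrices to grow slowly. Band-limited perturbations that decay fast enough then have a scattering matrix. A finite-volume version of Ledrappier's entropy argument \cite{Led86} shows that all these matrices preserve a common measure on the projective line. They play the role of the holonomy loops of \cite{BGV03}. A second barrier argument shows that no such measure exists.

This proof is by contradiction, so it does not give the small-disorder asymptotics of $L$ predicted in \cite{Van25}. We also leave open the continuum model and the spectral measures whose absolutely continuous part is not bounded below on any arc.

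\subsubsection*{Organization of the paper}
Section~\ref{sec:tools} contains the Gaussian tools: a splitting of the potential (Lemma~\ref{lem:split}) and the comparison result (Lemma~\ref{lem:comp}). In Section~\ref{sec:finite} we deduce concentration, almost additivity and Proposition~\ref{prop:rate}. Theorem~\ref{th:pos} is proved in Section~\ref{sec:pos}. In Section~\ref{sec:loc} we use Birkhoff sums and a finite-range truncation to prove Theorems~\ref{th:loc} and~\ref{th:dyn}.

\section{Tools for a correlated Gaussian potential}\label{sec:tools}

Intervals are subsets of $\Z$, except for the energy intervals $J$. The letters $C$ and $c$ denote positive constants that may change from line to line.

For a potential $U:\Z\to\CC$ and $I=[\alpha,\beta]$, let $H_I(U)$ be the restriction of the operator to $I$, let $A_I(U)$ be the transfer matrix, and set $P_I(U):=\det(E-H_I(U))$. The argument $U$ is omitted when $U=V$. With the conventions $P_{[k,k-1]}=1$ and $P_{[k,k-2]}=0$, the following standard identities hold for $x\in I$, all terms being evaluated at $U$:
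\begin{gather}
P_I=(E-U_x)P_{[\alpha,x-1]}P_{[x+1,\beta]}-P_{[\alpha,x-2]}P_{[x+1,\beta]}-P_{[\alpha,x-1]}P_{[x+2,\beta]}\,,\label{eq:expand}\\
A_I=\begin{pmatrix}P_{[\alpha,\beta]}&-P_{[\alpha+1,\beta]}\\P_{[\alpha,\beta-1]}&-P_{[\alpha+1,\beta-1]}\end{pmatrix}.\label{eq:entries}
\end{gather}
If $P_I\ne0$, then $G_I:=(H_I-E)^{-1}$ satisfies
\begin{equation}\label{eq:green}
|G_I(x,y)|=|G_I(y,x)|=\frac{|P_{[\alpha,x-1]}|\,|P_{[y+1,\beta]}|}{|P_I|}\qquad\text{for }\alpha\le x\le y\le\beta\,.
\end{equation}
The operator norms of $T_j$ and $T_j^{-1}$ are at most $1+|U_j-E|$, both for the Euclidean norm, which is our default, and for the maximum norm. In particular
\begin{equation}\label{eq:trivial}
|P_I(U)|\le\|A_I(U)\|\le\prod_{j\in I}\big(1+|U_j-E|\big)\,.
\end{equation}
Recall also that $\|A^{-1}\|=\|A\|\ge1$ for $A\in\mathrm{SL}_2(\CC)$.

\subsection{Splitting the potential}

\begin{lemma}\label{lem:split}
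There is a real sequence $q=(q_j)_{j\in\Z}$ with $q_0>0$ and
\begin{equation}\label{eq:q}
\sum_{|j|\ge r}|q_j|\le C\ee^{-r^{9/10}}\qquad\text{for all }r\ge0\,,
\end{equation}
such that $V$ has the law of $W+q*\xi$. Here $\xi$ is an i.i.d.\ standard normal sequence and $W$ is an independent centered stationary ergodic Gaussian sequence.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:split}]
The measure $\sigma$ is symmetric. Hence there is a non-zero even function $\phi\ge0$ on the circle, of Gevrey class $20/19$, with $\phi(\theta)^2\dd\theta/2\pi\le\sigma(\dd\theta)$: take a small bump supported in the arc of Assumption~\ref{ass} and add its mirror image. The Fourier coefficients $q_j$ of $\phi$ are real, $q_0>0$, and $|q_j|\le C\exp(-c|j|^{19/20})$, which gives \eqref{eq:q}. The spectral measure of $q*\xi$ is $\phi^2\dd\theta/2\pi$. We take for $W$ a Gaussian sequence with spectral measure $\sigma-\phi^2\dd\theta/2\pi$. This measure has no atoms, so $W$ is ergodic.
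\end{proof}

From now on $V=W+q*\xi$, and we call $W$ the \emph{background}. We write $\prob$, $\Ex$ and $\|\cdot\|_p$ for probability, expectation and $L^p$ norms with respect to $\xi$ and its independent copies, the background being frozen. Up to and including Proposition~\ref{prop:main}, $W$ is an \emph{arbitrary} real sequence, $E\in\R$ is arbitrary, and constants depend only on $q$. The size of a finite interval is measured by
\begin{equation*}
N_I:=\sum_{j\in I}\big(1+|W_j-E|\big)\ge|I|\,.
\end{equation*}

\subsection{An estimate for Laurent polynomials}

\begin{lemma}\label{lem:laurent}
Let $n\ge1$ and let $f(z)=\sum_{|k|\le n}c_kz^k$ be real on the unit circle and not identically zero. Set $F(y):=\frac1{2\pi}\int_{-\pi}^\pi\log|f(\ee^{y+\ii\theta})|\,\dd\theta$. Given $s\ge2\log(4n)$, let $d-1$ be the number of zeros of $f$ in $\{\ee^{-s}\le|z|\le\ee^s\}$, counted with multiplicity. Then $F(0)\ge\log|c_n|$ and
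\begin{equation}\label{eq:jensen}
d\le1+\frac2s\big(F(2s)-F(0)\big)\,.
\end{equation}
Moreover, for $0\le y\le s/2$ and $p\ge1$, with a universal constant $C$,
\begin{equation}\label{eq:circle}
0\le F(y)-F(0)\le yd\quad\text{and}\quad\bigg(\int_{-\pi}^\pi\Big|\log|f(\ee^{y+\ii\theta})|-F(y)\Big|^p\frac{\dd\theta}{2\pi}\bigg)^{1/p}\le Cpd\,.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:laurent}]
Write $f(z)=cz^k\prod_i(z-z_i)$, with at most $2n$ non-zero roots $z_i$. Jensen's formula gives
\begin{equation*}
F(y)=\log|c|+ky+\sum_i\max\{y,\log|z_i|\}\,.
\end{equation*}
Thus $F$ is convex and $F(0)\ge\log|c|$, where $c=c_n$ if $c_n\ne0$. Since $f(1/\bar z)=\overline{f(z)}$, the function $F$ is even, so it is non-decreasing on $[0,\infty)$. The total jump of $F'$ on $[-s,s]$ is $d-1=2F'(s+)$. By convexity, $F'(s+)\le(F(2s)-F(0))/s$ and $F(y)-F(0)\le yF'(s+)$. This proves \eqref{eq:jensen} and the first part of \eqref{eq:circle}.

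Next, with $r_i:=\exp(-|y-\log|z_i||)\le1$ and $\theta_i:=\arg z_i$, we have
\begin{equation*}
\log|f(\ee^{y+\ii\theta})|-F(y)=\sum_i\log\big|1-r_i\ee^{\ii(\theta-\theta_i)}\big|\,.
\end{equation*}
For $0\le r\le1$ one has $|\sin(\theta/2)|\le|1-r\ee^{\ii\theta}|\le2$, so each term has $L^p$ norm at most $Cp$. We use this for the $d-1$ roots in the annulus. The other roots have $r_i\le\ee^{-s/2}\le1/(4n)$, so together they contribute at most $1$ in absolute value.
\end{proof}

\subsection{A comparison result at complex angles}
Let $B$ be an interval, finite or not, and let $\xi'$ be an independent copy of $\xi$. Put $X:=q*(\xi\ind_B)$, $X':=q*(\xi'\ind_B)$ and $Z:=X-\ii X'$. For $z\in\CC\setminus\{0\}$ define
\begin{equation}\label{eq:Vz}
V(z):=V-X+\tfrac12\big(zZ+z^{-1}\bar Z\big)\,.
\end{equation}
On the unit circle this is the Gaussian interpolation $V(\ee^{\ii\theta})=V-X+X\cos\theta+X'\sin\theta$, which has the law of $V$. In particular $V(1)=V$, and $V(\ii)$ is obtained from $V$ by resampling $\xi$ in $B$.

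For a non-empty finite interval $I$, the function $f(z):=P_I(V(z))$ is a Laurent polynomial with $n=|I|$, and it is real on the unit circle. Replacing $Z$ by $\ee^{\ii\theta}Z$ preserves the law of $(V-X,Z)$, turns $f(z)$ into $f(\ee^{\ii\theta}z)$, and changes neither $F$ nor $d$. So, if $f$ is almost surely not identically zero, averaging over $\theta$ and using \eqref{eq:circle} gives
\begin{equation}\label{eq:rot}
\big\|\log|f(z)|-F(y)\big\|_p\le Cp\,\|d\|_p\qquad\text{for each fixed $z$ with }|z|=\ee^y,\ 0\le y\le s/2\,.
\end{equation}
We first record a crude bound.

\begin{lemma}\label{lem:crude}
For every finite interval $I$ and $p\ge1$ one has $\|\log|P_I|\|_p\le CpN_I$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:crude}]
The positive part is at most $\sum_{j\in I}|V_j-E|$ by \eqref{eq:trivial}. For the negative part take $B=\Z$. The coefficient $c_n$ of $f$ is $\prod_{j\in I}(-Z_j/2)$, so $F(0)\ge\sum_{j\in I}\log|Z_j/2|$. All the $Z_j$ have the same non-degenerate complex Gaussian law, whence $\|\log|Z_j/2|\|_p\le Cp$. We conclude by \eqref{eq:rot} with $z=1$ and $d\le2|I|+1$.
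\end{proof}

In particular $P_I\neq0$ almost surely, so \eqref{eq:rot} holds for every $B$. The next lemma is the counterpart of the comparison lemma of \cite{GLZ26}. Fix $N_0\ge2$ such that $N^{2/5}\ge10\log N$ for all $N\ge N_0$, and write $\Delta^-:=\max\{-\Delta,0\}$.

\begin{lemma}\label{lem:comp}
Let $N\ge\max\{N_I,N_0\}$ and $|z|=\ee^y$ with $0\le y\le5\log N$. Set $\Delta_I:=\log|P_I(V(z))|-\log|P_I|$. Then for all $p\ge1$
\begin{equation*}
\|\Delta_I\|_p\le Cp^2(1+y)\big(|B\cap I|+N^{3/5}\big)\quad\text{and}\quad\|\Delta_I^-\|_p\le Cp^2\big(|B\cap I|+N^{3/5}\big)\,.
\end{equation*}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:comp}]
We apply Lemma~\ref{lem:laurent} with $s:=N^{2/5}$, so that $s\ge2\log(4|I|)$ and $y\le s/2$. By \eqref{eq:trivial} and \eqref{eq:Vz},
\begin{equation*}
F(2s)\le\sum_{j\in I}|V_j-X_j-E|+\sum_{j\in I}\log\big(1+\ee^{2s}|Z_j|\big)\,.
\end{equation*}
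The first sum has $L^p$ norm at most $CpN$. At most $|B\cap I|+2N^{3/5}$ sites of $I$ are within distance $N^{3/5}$ of $B$, and for them we bound the logarithm by $2s+|Z_j|$. For the other sites we bound it by $\ee^{2s}|Z_j|$, whose $L^p$ norm is at most $Cp\exp(2N^{2/5}-N^{27/50})\le Cp$ by \eqref{eq:q}. Therefore
\begin{equation*}
F(2s)\le2s\big(|B\cap I|+2N^{3/5}\big)+R\quad\text{with}\quad\|R\|_p\le CpN\,.
\end{equation*}
Since $V(\ee^{\ii\theta})$ has the law of $V$, Lemma~\ref{lem:crude} gives $\|F(0)\|_p\le CpN$. Now \eqref{eq:jensen} yields
\begin{equation*}
\|d\|_p\le Cp\big(|B\cap I|+N^{3/5}\big)\,.
\end{equation*}
Finally, write
\begin{equation*}
\Delta_I=\big[\log|f(z)|-F(y)\big]+\big[F(y)-F(0)\big]-\big[\log|f(1)|-F(0)\big]\,.
\end{equation*}
The first and third brackets are bounded by \eqref{eq:rot}, and the second lies in $[0,yd]$ by \eqref{eq:circle}. Both claims follow.
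\end{proof}

\section{Finite-volume Lyapunov exponents}\label{sec:finite}

This section studies the averages over $\xi$
\begin{equation*}
\ell_I:=\Ex\big[\log|P_I|\big]\quad\text{and}\quad\lambda_I:=\Ex\big[\log\|A_I\|\big]\ge0\,,
\end{equation*}
which are functions of $W$ and $E$ and vanish when $I$ is empty. We apply Lemma~\ref{lem:comp} first at a real angle and then at an imaginary one.

\begin{lemma}\label{lem:conc}
For every finite interval $I$ and $p\ge2$ one has $\|\log|P_I|-\ell_I\|_p\le Cp^3N_I^{4/5}$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:conc}]
Let $N:=\max\{N_I,N_0\}$. Partition $\Z$ into intervals $B_1,\dots,B_k$ with $k\le CN^{2/5}$ and $|B_i\cap I|\le N^{3/5}$ for each $i$. Revealing $\xi$ on these blocks one after the other, we write $\log|P_I|-\ell_I=\sum_{i=1}^kD_i$ as a sum of martingale increments. The increment $D_i$ is a conditional expectation of $\log|P_I|-\log|P_I(V(\ii))|$, where \eqref{eq:Vz} is taken with $B=B_i$. Hence $\|D_i\|_p\le Cp^2N^{3/5}$ by Lemma~\ref{lem:comp}. Burkholder's inequality \cite{Bur88} and Minkowski's inequality give
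\begin{equation*}
\Big\|\sum_iD_i\Big\|_p\le(p-1)\Big\|\Big(\sum_iD_i^2\Big)^{1/2}\Big\|_p\le p\Big(\sum_i\|D_i\|_p^2\Big)^{1/2}\le Cp^3N^{4/5}\,.\qedhere
\end{equation*}
\end{proof}

\begin{lemma}\label{lem:cut}
For every $I=[\alpha,\beta]$ and $x\in I$ one has $|\ell_I-\ell_{[\alpha,x-1]}-\ell_{[x+1,\beta]}|\le CN_I^{4/5}$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:cut}]
It suffices to prove the bound $CN^{4/5}$ for every $N\ge N_I$ that exceeds a constant depending on $q$. Call an event \emph{likely} if its probability tends to one as $N\uparrow\infty$, uniformly over $W$, $E$, $I$ and $x$ with $N_I\le N$. Put
\begin{equation*}
w:=\lceil N^{2/3}\rceil\,,\qquad B:=[x-w,x+w]\,,\qquad z:=N^5\,,\qquad U:=V(z)\,.
\end{equation*}
We have $|\mathrm{Im}\,U_j|=\frac12(N^5-N^{-5})|X'_j|$. For $j\in B$ the Gaussian variable $X'_j$ has variance at least $q_0^2$, so $\prob[|X'_j|<1/N]\le C/N$. By union bounds, it is likely that
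\begin{equation}\label{eq:barrier}
N^3+1\le|U_j-E|\le N^6\quad\text{and}\quad1+|V_j-E|\le2N\qquad\text{for all }j\in B\cap I\,.
\end{equation}

Set $a_k:=|P_{[\alpha,k]}(U)|$ and $b_k:=|P_{[\alpha,k]}(V)|$. We claim that $a_{x-2}\le a_{x-1}$ is likely. Suppose that \eqref{eq:barrier} holds and that $a_{x-1}<a_{x-2}$. For $k\in B\cap I$, the three-term recursion for the determinants gives $a_k+a_{k-2}\ge(N^3+1)a_{k-1}$. So $a_k<a_{k-1}$ implies $a_{k-2}\ge N^3a_{k-1}>a_{k-1}$, and we can iterate this downwards from $k=x-1$. If $\alpha\ge x-w$ we reach $1=a_{\alpha-1}<a_{\alpha-2}=0$, which is absurd. Hence $k_0:=x-w-1\ge\alpha$ and
\begin{equation*}
a_{k_0}\ge N^{3(w-1)}\max\{a_{x-1},a_{x-2}\}\,.
\end{equation*}
For the potential $V$, the vector $(P_{[\alpha,k_0]},P_{[\alpha,k_0-1]})$ is obtained from $(P_{[\alpha,x-1]},P_{[\alpha,x-2]})$ by applying $w$ matrices $T_j^{-1}$ with $j\in B\cap I$. Thus
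\begin{equation*}
b_{k_0}\le(2N)^w\max\{b_{x-1},b_{x-2}\}\,.
\end{equation*}
Dividing these two bounds we get, for large $N$ and in the notation of Lemma~\ref{lem:comp},
\begin{equation}\label{eq:unlikely}
|\Delta_{[\alpha,k_0]}|+\Delta^-_{[\alpha,x-1]}+\Delta^-_{[\alpha,x-2]}\ge3(w-1)\log N-w\log(2N)\ge w\log N\,.
\end{equation}
The interval $[\alpha,k_0]$ does not meet $B$. So, by the two bounds of Lemma~\ref{lem:comp}, the left-hand side of \eqref{eq:unlikely} has expectation at most $C(N^{3/5}\log N+w)=o(w\log N)$. Markov's inequality proves the claim.

By symmetry, $|P_{[x+2,\beta]}(U)|\le|P_{[x+1,\beta]}(U)|$ is likely too. When both inequalities and \eqref{eq:barrier} hold, identity \eqref{eq:expand} reads
\begin{equation*}
P_I(U)=(E-U_x-r)\,P_{[\alpha,x-1]}(U)\,P_{[x+1,\beta]}(U)\quad\text{with }|r|\le2\,,
\end{equation*}
and $0\le\log|E-U_x-r|\le7\log N$. Hence, with probability at least $1/2$,
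\begin{equation*}
\big|\ell_I-\ell_{[\alpha,x-1]}-\ell_{[x+1,\beta]}\big|\le7\log N+\sum_{I'}\Big(|\Delta_{I'}|+\big|\log|P_{I'}|-\ell_{I'}\big|\Big)\,,
\end{equation*}
where $I'$ ranges over $I$, $[\alpha,x-1]$ and $[x+1,\beta]$. The left-hand side does not depend on $\xi$ or $\xi'$. The right-hand side is non-negative, and by Lemmas~\ref{lem:comp} and~\ref{lem:conc} its expectation is at most $C(N^{2/3}\log N+N^{4/5})$. This proves the lemma.
\end{proof}

We collect these results in the form used later.

\begin{proposition}\label{prop:main}
There exists $C>0$, depending only on $q$, such that the following properties hold for every real sequence $W$, every $E\in\R$ and every finite interval $I$:
\begin{enumerate}[label=(\roman*)]
\item for all $p\ge2$, $\ \|\log|P_I|-\lambda_I\|_p+\big\|\log\|A_I\|-\lambda_I\big\|_p\le Cp^3N_I^{4/5}$;
\item if $I$ is the disjoint union of intervals $I_1$ and $I_2$, then $0\le\lambda_{I_1}+\lambda_{I_2}-\lambda_I\le CN_I^{4/5}$;
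\item if $I$ is the disjoint union of intervals $I_1,\dots,I_k$ of length $m$, then
\begin{equation*}
0\le\sum_{i=1}^k\lambda_{I_i}-\lambda_I\le Cm^{-1/5}N_I\,.
\end{equation*}
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
By \eqref{eq:entries}, $\log\|A_I\|$ is within $\log2$ of $\max_{I'}\log|P_{I'}|$, where $I'$ ranges over the intervals obtained from $I$ by deleting none, one or both of its endpoints. Lemma~\ref{lem:cut}, with $x$ an endpoint, gives $|\ell_{I'}-\ell_I|\le CN_I^{4/5}$ for these intervals. Lemma~\ref{lem:conc} then yields $\|\log\|A_I\|-\ell_I\|_p\le Cp^3N_I^{4/5}$, and in particular $|\lambda_I-\ell_I|\le CN_I^{4/5}$. This proves (i).

The lower bounds in (ii) and (iii) express the submultiplicativity of the norm. The upper bound in (ii) follows from the estimates just obtained and from Lemma~\ref{lem:cut}, applied with $x$ the endpoint of $I_1$ adjacent to $I_2$.

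For (iii), merge neighboring intervals in pairs starting from the left, and repeat until only $I$ remains. The intervals $I'$ created in round $r\ge1$ are disjoint and have length at least $2^{r-1}m$. By (ii), creating $I'$ costs at most $CN_{I'}^{4/5}\le C|I'|^{-1/5}N_{I'}$. So round $r$ costs at most $C(2^{r-1}m)^{-1/5}N_I$, and it remains to sum over $r$.
\end{proof}

From here on $W$ is random again, and constants may depend on its law.

\begin{proof}[Proof of Proposition~\ref{prop:rate}]
Apply Proposition~\ref{prop:main}(iii) to $I=[1,kn]$ with $m=n$, and average over $W$. Since $\bbE[N_I]\le C(1+|E|)kn$, we get $0\le L_n(E)-L_{kn}(E)\le C(1+|E|)n^{-1/5}$. Now let $k\uparrow\infty$.
\end{proof}

\section{Positivity of the Lyapunov exponent}\label{sec:pos}

Each $L_n$ is continuous by dominated convergence, so $L$ is continuous by Proposition~\ref{prop:rate}. In this section we fix $E\in\R$ and show that $L(E)=0$ is impossible.

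\subsection{Scattering matrices}
Set $\Phi_j:=A_{[1,j]}$ for $j\ge0$ and $\Phi_j:=A_{[j+1,0]}^{-1}$ for $j<0$, so that $\Phi_0=1$ and $\Phi_j=T_j\Phi_{j-1}$ for all $j\in\Z$.

\begin{lemma}\label{lem:growth}
If $L(E)=0$, then almost surely there exists $K<\infty$ such that
\begin{equation}\label{eq:growth}
\|\Phi_j\|\le\exp\big\{K(1+|j|)^{5/6}\big\}\quad\text{and}\quad|V_j|\le K(1+|j|)\qquad\text{for all }j\in\Z\,.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:growth}]
The second bound follows from $\bbE|V_0|<\infty$ and the Borel--Cantelli lemma. For the first, Proposition~\ref{prop:main}(ii) gives $\lambda_{[1,k]}\le\lambda_{[1,n]}+CN_{[1,n]}^{4/5}$ for $k\le n$. Part (i) with $p=100$ gives
\begin{equation*}
\Ex\Big[\max_{1\le k\le n}\big|\log\|\Phi_k\|-\lambda_{[1,k]}\big|\Big]\le Cn^{1/100}N_{[1,n]}^{4/5}\,.
\end{equation*}
We have $\bbE[N_{[1,n]}^{4/5}]\le Cn^{4/5}$ by Jensen's inequality, and $\bbE[\lambda_{[1,n]}]=nL_n(E)\le Cn^{4/5}$ by Proposition~\ref{prop:rate}. Hence $\bbE[\max_{1\le k\le n}\log\|\Phi_k\|]\le Cn^{81/100}$. As $81/100<5/6$, Markov's inequality and the Borel--Cantelli lemma along powers of $2$ give the claim for $j>0$. The case $j<0$ is symmetric.
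\end{proof}

Put $Y_j:=-\Phi_j^{-1}\left(\begin{smallmatrix}1&0\\0&0\end{smallmatrix}\right)\Phi_{j-1}$. For any sequence $g:\Z\to\CC$, a telescoping product gives
\begin{equation}\label{eq:M}
M_{[\alpha,\beta]}(g):=\Phi_\beta^{-1}A_{[\alpha,\beta]}(V+g)\,\Phi_{\alpha-1}=(1+g_\beta Y_\beta)\cdots(1+g_\alpha Y_\alpha)\in\mathrm{SL}_2(\CC)\,.
\end{equation}
Let $\mathcal G$ be the space of sequences $q*v$ with $v$ real and finitely supported. Under \eqref{eq:growth},
\begin{equation}\label{eq:Y}
\|Y_j\|\le\exp\big\{2K(2+|j|)^{5/6}\big\}\,.
\end{equation}
Since $5/6<9/10$, it follows from \eqref{eq:q} that $\sum_j|g_j|\|Y_j\|<\infty$ for $g\in\mathcal G$. Thus $M_I(tg)$ is also defined for infinite intervals $I$, as a convergent product, and it is an entire function of $t\in\CC$. We call $M(g):=M_\Z(g)$ the \emph{scattering matrix} of $g$. It belongs to $\mathrm{SL}_2(\R)$, and it is continuous on each finite-dimensional subspace of $\mathcal G$.

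\subsection{An invariance principle}

\begin{lemma}\label{lem:inv}
If $L(E)=0$, then almost surely there is a probability measure on the projective line $\R\mathrm P^1$ that is invariant under $M(g)$ for all $g\in\mathcal G$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:inv}]
We first find long intervals whose transfer matrix retains little information about the noise near the origin. Let $u$ be independent of everything else, with the uniform law $\mathfrak m$ on $\R\mathrm P^1$. Let $\mathcal F_i$ be the $\sigma$-field generated by $W$ and $(\xi_j)_{j\ge i}$. Given $n$, let $\nu_i$ be the conditional law of $A_{[1,n]}u$ given $\mathcal F_i$, and set $h_i:=\bbE[\mathcal H(\nu_i|\mathfrak m)]$, where $\mathcal H$ is the relative entropy.

The image of $\mathfrak m$ under $A\in\mathrm{SL}_2(\R)$ has density at most $\|A\|^2$. By convexity of $\mathcal H$, we get $0\le h_i\le2nL_n(E)$. For $i<j$ we have $\nu_j=\bbE[\nu_i|\mathcal F_j]$, so that $h_i-h_j=\bbE[\mathcal H(\nu_i|\nu_j)]\ge0$. Given $k\ge1$, take $n=2k(l+1)$ with $l\ge1$. The sum of $h_{i-k}-h_{i+k}$ over $i\in\{2k,4k,\dots,2lk\}$ telescopes, so one of its terms is at most $8kL_n(E)$. This tends to $0$ as $l\uparrow\infty$.

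We now translate such a site $i$ to the origin and use Pinsker's inequality. For every $k$ we obtain a deterministic interval $I_k=[\alpha,\beta]\supseteq[-k,k]$ such that the conditional laws $\nu^-$ and $\nu^+$ of $A_{I_k}u$, given $\mathcal F_{-k}$ and $\mathcal F_k$ respectively, satisfy
\begin{equation}\label{eq:TV}
\bbE\big[\|\nu^--\nu^+\|_{\mathrm{TV}}\big]\le1/k\,.
\end{equation}

\smallskip
Fix $r\ge1$ and let $k>r$. With two further independent copies $\xi'$ and $\xi''$ of $\xi$, set
\begin{equation*}
g:=q*\big((\xi'-\xi)\ind_{[-r,r]}\big)\quad\text{and}\quad\widetilde V:=V+q*\big((\xi''-\xi)\ind_{(-\infty,-k-1]}\big)\,.
\end{equation*}
A tilde will mark the objects built from $\widetilde V$ instead of $V$. Define the random directions
\begin{equation*}
\zeta:=\Phi_\beta^{-1}A_{I_k}(\widetilde V)\,u\quad\text{and}\quad\zeta':=\Phi_\beta^{-1}A_{I_k}(\widetilde V+g)\,u\,,
\end{equation*}
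and let $\mu_k$ and $\mu_k'$ be their conditional laws given $(W,\xi,\xi')$. Then $\mu_k$ is the image of $\nu^-$ under $\Phi_\beta^{-1}$, so it does not depend on $\xi'$. The measure $\mu'_k$ is the image under the same matrix of $\nu^-$, the latter being evaluated with $\xi'$ in place of $\xi$ on $[-r,r]$. This replacement preserves the law of the noise and does not affect $\nu^+$. So \eqref{eq:TV} gives
\begin{equation}\label{eq:TV2}
\bbE\big[\|\mu_k-\mu'_k\|_{\mathrm{TV}}\big]\le2/k\,.
\end{equation}

On the other hand, \eqref{eq:M} shows that
\begin{equation*}
\zeta'=R\,\widetilde M_{I_k}(g)\,R^{-1}\zeta\quad\text{with}\quad R:=\Phi_\beta^{-1}\widetilde\Phi_\beta=M_{[1,\beta]}(\widetilde V-V)\,.
\end{equation*}
The following three limits hold in probability as $k\uparrow\infty$.
\begin{itemize}[label=--,leftmargin=0.7cm]
\item $R\to1$. Indeed $\|R-1\|\le\exp\{\sum_{j\ge1}|\widetilde V_j-V_j|\|Y_j\|\}-1$, and $\bbE|\widetilde V_j-V_j|\le C\exp\{-(j+k)^{9/10}\}$ for $j\ge1$. By \eqref{eq:Y}, the sum tends to $0$ in $L^1$ on the event that \eqref{eq:growth} holds with any given constant $K$.
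\item $\widetilde M_{I_k}(g)-\widetilde M(g)\to0$, because this difference has the law of $M_{I_k}(g)-M(g)$.
\item $\widetilde M(g)-M(g)\to0$. Indeed, $M(g)$ is a measurable function of $(W,\xi,\xi')$, so it can be approximated in probability by functions of $W$, $\xi'$ and finitely many $\xi_j$. For large $k$ these functions are unchanged when $\xi$ is resampled on $(-\infty,-k-1]$, and the resampling preserves the law.
\end{itemize}
Hence $\dist(\zeta',M(g)\zeta)\to0$ in probability. Let $\mathcal W$ be the Wasserstein distance of order one between probability measures on $\R\mathrm P^1$. Together with \eqref{eq:TV2}, we obtain $\bbE[\mathcal W(M(g)\mu_k,\mu_k)]\to0$. Since $\mu_k$ does not depend on $\xi'$, it follows that almost surely
\begin{equation*}
\inf_\mu\ \bbE\big[\mathcal W(M(g)\mu,\mu)\,\big|\,W,\xi\big]=0\,.
\end{equation*}
The integral over $\xi'$ is continuous in $\mu$, so the infimum is attained by compactness. Given $(W,\xi)$, the law of $(\xi'-\xi)\ind_{[-r,r]}$ has full support in $\R^{2r+1}$. By continuity, a minimizer is therefore invariant under $M(q*v)$ for every real $v$ supported in $[-r,r]$. The sets of measures with this property are compact, non-empty and decreasing in $r$. Any element of their intersection proves the lemma.
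\end{proof}

\subsection{Absence of a common eigenvector}
The next lemma is deterministic.

\begin{lemma}\label{lem:irr}
If \eqref{eq:growth} holds, then the matrices $M(g)$, $g\in\mathcal G$, have no common eigenvector in $\CC^2$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:irr}]
Suppose that $\eta\ne0$ is a common eigenvector, and let $g\in\mathcal G$. The entire function $t\mapsto\det(M(tg)\eta,\eta)$ vanishes on $\R$. So $M(tg)\eta=\chi(t)\eta$ for all $t\in\CC$, where $\chi$ is entire and has no zeros. By dominated convergence,
\begin{equation*}
\log|\chi(t)|\le\sum_j\log\big(1+|t|\,|g_j|\,\|Y_j\|\big)=o(|t|)\qquad\text{as }|t|\uparrow\infty\,.
\end{equation*}
A harmonic function on $\CC$ with such an upper bound is constant. Thus $\chi\equiv\chi(0)=1$, and we can define
\begin{equation}\label{eq:jost}
\begin{pmatrix}\psi_{j+1}(t)\\\psi_j(t)\end{pmatrix}:=\Phi_j\,M_{(-\infty,j]}(tg)\,\eta=\Phi_j\,M_{[j+1,\infty)}(tg)^{-1}\eta\,.
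\end{equation}
By \eqref{eq:M}, $\psi(t)$ solves the difference equation with potential $V+tg$. It is entire in $t$, and $(\psi_1(0),\psi_0(0))=\eta$.

We now choose $g$. Let $w$ be a large integer. If $v_{-w},\dots,v_w$ are independent and uniform on $[-1,1]$, then for $|j|\le w$ the probability that $|(q*v)_j|<w^{-2}$ is at most $w^{-2}/q_0$. By a union bound and \eqref{eq:q}, there exists $g=q*v\in\mathcal G$ such that
\begin{equation*}
|g_j|\ge w^{-2}\ \text{ for }|j|\le w\quad\text{and}\quad|g_j|\le C\ee^{-i^{9/10}}\ \text{ for }|j|=w+i,\ i\ge1\,.
\end{equation*}
Let $|t|=\exp(w^{5/6})$. In what follows, constants may depend on $K$ and $E$, but not on $w$ or $t$. For $|j|=w+i$, bound \eqref{eq:Y} gives $|tg_j|\|Y_j\|\le\exp(C_1w^{5/6}-\frac12i^{9/10})$. This is at most $\exp(-\frac14i^{9/10})$, except for $O(w^{25/27})$ values of $i$. Therefore
\begin{equation*}
\sum_{|j|>w}\log\big(1+|tg_j|\,\|Y_j\|\big)\le Cw^{5/6+25/27}=o(w^{11/6})\,.
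\end{equation*}
Using the first expression in \eqref{eq:jost} for $j=-w-1$ and the second for $j=w$, we deduce
\begin{equation}\label{eq:edge}
|\psi_{-w-1}(t)|+|\psi_{w+1}(t)|\le\exp\{o(w^{11/6})\}\,.
\end{equation}

For $|j|\le w$ and large $w$ we have $|V_j+tg_j-E|\ge2\exp(\frac12w^{5/6})$. Setting $m_k:=\max_{|j|\le k}|\psi_j(t)|$, the difference equation gives $m_k\le\exp(-\frac12w^{5/6})\,m_{k+1}$ for $0\le k\le w$. In particular $m_{w+1}$ is attained at $\pm(w+1)$, and by \eqref{eq:edge}
\begin{equation*}
m_1\le\exp\big\{-\tfrac12w^{11/6}+o(w^{11/6})\big\}\,,
\end{equation*}
uniformly on the circle $|t|=\exp(w^{5/6})$. By the maximum principle, the same bound holds for $|\psi_0(0)|$ and $|\psi_1(0)|$. Letting $w\uparrow\infty$ we get $\eta=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:pos}]
Suppose that $L(E)=0$. Pick a realization for which \eqref{eq:growth} holds and Lemma~\ref{lem:inv} provides a measure $\mu$. We argue as in \cite{Fur63}. The stabilizer of $\mu$ is a closed subgroup of $\mathrm{SL}_2(\R)$ that contains all the $M(g)$. If it is compact, it is conjugate to a subgroup of $\mathrm{SO}_2$, so its elements have a common eigenvector in $\CC^2$.

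If it is not compact, it contains matrices $S_n$ such that $S_n/\|S_n\|$ converges to a matrix of rank one. Then $\mu$ is carried by the kernel and the image of this matrix. Each $M(tg)$ with $t\in\R$ permutes the one or two points of the support of $\mu$, and by continuity in $t$ it fixes them. In both cases we contradict Lemma~\ref{lem:irr}.
\end{proof}

\section{Spectral and dynamical localization}\label{sec:loc}

It remains to pass from one energy at a time to all energies simultaneously. We prove a two-box estimate of the type used in \cite{vDK89}. For i.i.d.\ potentials, related deductions of localization from large deviation bounds are given in \cite{B+19,JZ19}.

\subsection{Birkhoff sums for the background}
Fix a compact interval $J\subset\R$ and $\eps>0$. Constants may now depend on both. Put $\mathcal N_n:=\sum_{|j|\le3n}(1+|W_j|)$. We say that $W$ is \emph{$n$-regular} if $\mathcal N_n\le8n\,\bbE[1+|W_0|]$ and
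\begin{equation*}
\big|\lambda_I-|I|\,L(E)\big|\le\eps n\qquad\text{for all }E\in J\text{ and all intervals }I\subseteq[-2n,2n]\,.
\end{equation*}

\begin{lemma}\label{lem:reg}
Almost surely, $W$ is $n$-regular for all large $n$. Moreover, there exists $c>0$ such that $\bbP[W\text{ is not $n$-regular}]\le2\exp(-cn/\|\Gamma_{6n+1}\|)$ for all large $n$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:reg}]
Given $m\ge1$, let $\Theta(W)$ be the function $E\mapsto\lambda_{[1,m]}/m$, seen as an element of the Banach space $C(J)$. Then $\bbE[\Theta]=L_m$, and $\|\Theta(W)\|\le C\max_{1\le j\le m}\log(2+|W_j|)$ by \eqref{eq:trivial}. Denote the shift by $\vartheta$.

Suppose that $n\ge m$ is large and that $\mathcal N_n$ satisfies the required bound. Let $I\subseteq[-2n,2n]$. For each of the $m$ tilings of $\Z$ by intervals $[x+1,x+m]$, the union of the tiles with $x\in I$ differs from $I$ by at most $2m$ sites. Adding or deleting an endpoint of an interval in $[-3n,3n]$ changes $\lambda$ by at most $C\log n$. We apply Proposition~\ref{prop:main}(iii) to these unions and average over the tilings, obtaining for all $E\in J$
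\begin{equation*}
\Big|\lambda_I-\sum_{x\in I}\Theta(\vartheta^xW)(E)\Big|\le Cm^{-1/5}n+Cm\log n\,.
\end{equation*}
Also, $|I|\,|L_m(E)-L(E)|\le Cm^{-1/5}n$ by Proposition~\ref{prop:rate}. Fix $m$ so that these errors add up to at most $\eps n/2$ for large $n$. Then $W$ is $n$-regular as soon as the bound on $\mathcal N_n$ holds and
\begin{equation*}
S_n(\Theta):=\max_{I\subseteq[-2n,2n]}\Big\|\sum_{x\in I}\big(\Theta(\vartheta^xW)-\bbE[\Theta]\big)\Big\|\le\frac{\eps n}2\,.
\end{equation*}
Birkhoff's theorem holds for integrable functions with values in a separable Banach space \cite[\S4.2]{Kre85}. Applied to $\vartheta$ and $\vartheta^{-1}$, it gives $S_n(\Theta)=o(n)$ and $\mathcal N_n/n\to6\,\bbE[1+|W_0|]$ almost surely. This proves the first claim.

\smallskip
For the second claim, let $\tau\ge2$ and let $\bar\Theta(W)$ be $\Theta$ evaluated at the sequence $W$ clipped to $[-\tau,\tau]$. It is a bounded function of $(W_1,\dots,W_m)$. It is also Lipschitz, because the local Lipschitz constant of $\log\|A_{[1,m]}\|$ in each $V_j$ is at most $\prod_{i=1}^m(1+|V_i-E|)$. With $\rho_j:=\max\{|W_j|-\tau/2,0\}$, we have $\|\Theta-\bar\Theta\|\le C_2\sum_{j=1}^m\rho_j$, where $C_2$ does not depend on $\tau$. Hence
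\begin{equation*}
S_n(\Theta)\le\Sigma_n:=S_n(\bar\Theta)+C_2m\sum_{|j|\le3n}\big(\rho_j+\bbE[\rho_j]\big)\,.
\end{equation*}
Birkhoff's theorem and bounded convergence give $\bbE[S_n(\bar\Theta)]=o(n)$. So we can fix $\tau$ such that $\bbE[\Sigma_n]\le\eps n/4$ for large $n$.

Both $\Sigma_n$ and $\mathcal N_n$ are $C\sqrt n$-Lipschitz functions of the Gaussian vector $(W_j)_{|j|\le3n}$, whose covariance matrix is dominated by $\Gamma_{6n+1}$ as a quadratic form. As in \cite[Section~2.1]{GLZ26}, we write this vector as a linear image of a standard one and apply Gaussian concentration. Each of the two functions exceeds its mean by $tn$ with probability at most $\exp(-ct^2n/\|\Gamma_{6n+1}\|)$, which completes the proof.
\end{proof}

\subsection{Finite-range truncation and a two-box estimate}
Fix $\delta\in(0,1/4)$. Call a compact interval $J$ \emph{$\delta$-small} if there exists $L_*>0$ such that $|L-L_*|\le\eps$ on $J$, where $\eps:=\delta L_*/30$. By Theorem~\ref{th:pos}, every compact interval is covered by finitely many $\delta$-small ones. We fix a $\delta$-small interval $J$ and use $n$-regularity with this value of $\eps$.

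Given $n$ and $k\in\{1,2,3\}$, we say that an interval $\Lambda\subseteq[-2n,2n]$ is \emph{$k$-good} for a real potential $U$ at energy $E$ if every non-empty interval $I\subseteq\Lambda$ satisfies
\begin{equation}\label{eq:good}
\dist\big(E,\spec H_I(U)\big)>\frac1k\,\ee^{-n^{6/7}}\quad\text{and}\quad\big|\log|P_I(U)|-L_*|I|\big|<7\eps n+k\,.
\end{equation}
Let $\Lambda_0$, $\Lambda_+$ and $\Lambda_-$ be the sets of integers in $[-\delta n,\delta n]$, $[2\delta n,2n]$ and $[-2n,-2\delta n]$. Let $\mathcal A_n$ be the event that, for the potential $V$ and at \emph{every} $E\in J$, either $\Lambda_0$ is $3$-good or both $\Lambda_+$ and $\Lambda_-$ are $3$-good.

\begin{lemma}\label{lem:twobox}
For all large $n$ and all $n$-regular $W$ one has $\prob[\mathcal A_n]\ge1-\exp(-n^{1/101})$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:twobox}]
First fix $E\in J$. For $I\subseteq[-2n,2n]$ we have $N_I\le Cn$. Proposition~\ref{prop:main}(i) with $p=n^{1/100}$ gives, for large $n$,
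\begin{equation*}
\prob\Big[\big|\log|P_I|-\lambda_I\big|>n^{5/6}\Big]\le\big(Cp^3n^{-1/30}\big)^p\le\ee^{-n^{1/100}}\,.
\end{equation*}
Suppose that none of these $O(n^2)$ events occurs. By regularity, $|\lambda_I-L_*|I||\le\eps n+\eps|I|\le6\eps n$, so the second condition in \eqref{eq:good} holds with $k=1$. For $x\le y$ in $I=[\alpha,\beta]$, Proposition~\ref{prop:main}(ii) and $\lambda_{[x,y]}\ge0$ give $\lambda_{[\alpha,x-1]}+\lambda_{[y+1,\beta]}-\lambda_I\le Cn^{4/5}$. By \eqref{eq:green} we get $|G_I(x,y)|\le\exp(4n^{5/6})$, so $\|G_I\|<\exp(n^{6/7})$. Therefore, for each of the three boxes $\Lambda$,
\begin{equation}\label{eq:fixedE}
\sup_{E\in J}\prob\big[\Lambda\text{ is not $1$-good for $V$ at }E\big]\le Cn^2\ee^{-n^{1/100}}\,.
\end{equation}

Next, goodness is stable. If $|U-U'|\le\exp(-n^{7/8})$ on $\Lambda$, then the ordered eigenvalues of $H_I(U)$ and $H_I(U')$ differ by at most $\exp(-n^{7/8})$. Under the first condition in \eqref{eq:good}, each factor $E-E_i$ of the determinant is then multiplied by $1+O(\exp(n^{6/7}-n^{7/8}))$. So, for large $n$ and $k\in\{1,2\}$, an interval that is $k$-good for $U$ at $E$ is $(k+1)$-good for $U'$ at $E$.

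\smallskip
We now truncate. For $i\in\{0,+,-\}$ let $B_i$ be the set of sites within distance $\delta n/3$ of $\Lambda_i$, and put $V^i:=W+q*(\xi\ind_{B_i})$. The sets $B_i$ are disjoint, so the three potentials are independent under $\prob$. Let $\mathcal T$ be the event that $|V-V^i|\le\exp(-n^{7/8})$ on $\Lambda_i$ for each $i$. Since $7/8<9/10$, bound \eqref{eq:q} and Markov's inequality give $\prob[\mathcal T^c]\le\exp(-n^{7/8})$ for large $n$.

Let $\mathcal B_i$ be the set of energies in $J$ at which $\Lambda_i$ is not $2$-good for $V^i$. These three random sets are independent. By \eqref{eq:fixedE} and stability,
\begin{equation*}
\sup_{E\in J}\prob[E\in\mathcal B_i]\le Cn^2\ee^{-n^{1/100}}\,.
\end{equation*}
As a function of $E$, $P_I(V^i)$ is a monic real polynomial of degree $|I|$. So, for each $I$, the energies that violate \eqref{eq:good} form at most $Cn$ closed intervals, and $\mathcal B_i$ is a union of at most $Cn^3$ closed intervals. If $\mathcal B_0$ meets $\mathcal B_\pm$, then the left endpoint of a component of one of the two sets belongs to the other. Conditioning on each of the two sets in turn, we find
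\begin{equation*}
\prob\big[\mathcal B_0\cap(\mathcal B_+\cup\mathcal B_-)\ne\emptyset\big]\le Cn^5\ee^{-n^{1/100}}\,.
\end{equation*}
If this intersection is empty and $\mathcal T$ occurs, then $\mathcal A_n$ occurs, again by stability.
\end{proof}

\subsection{Decay of eigenfunctions and correlators}
Let $\psi$ solve the difference equation $H\psi=E\psi$, and let $\Lambda=[\alpha,\beta]$ be $3$-good for $V$ at $E$. For $x\in\Lambda$ we have $\psi_x=-G_\Lambda(x,\alpha)\psi_{\alpha-1}-G_\Lambda(x,\beta)\psi_{\beta+1}$. By \eqref{eq:green} and \eqref{eq:good}, and since $15\eps=\delta L_*/2$, for large $n$ we get
\begin{equation}\label{eq:poisson}
|\psi_x|\le\exp\big\{\tfrac12\delta L_*n-L_*\dist(x,\Z\setminus\Lambda)\big\}\big(|\psi_{\alpha-1}|+|\psi_{\beta+1}|\big)\,.
\end{equation}
Note that $\dist(0,\Z\setminus\Lambda_0)\ge\delta n$ and $\dist(\pm n,\Z\setminus\Lambda_\pm)\ge(1-2\delta)n$. By Lemmas~\ref{lem:reg} and~\ref{lem:twobox}, and by the Borel--Cantelli lemma applied conditionally on $W$, almost surely $\mathcal A_n$ occurs for all large $n$.

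\begin{proof}[Proof of Theorem~\ref{th:loc}]
For each rational $\delta\in(0,1/4)$, cover $\R$ by countably many $\delta$-small intervals. Almost surely, for each of these pairs $(\delta,J)$, the event $\mathcal A_n$ occurs for all large $n$. Fix such a realization. Let $\psi$ be a non-zero polynomially bounded solution at an energy $E\in J$.

If $\Lambda_0$ were $3$-good at $E$ for infinitely many $n$, then \eqref{eq:poisson} would give $\psi_0=\psi_1=0$, hence $\psi=0$. So $\Lambda_+$ and $\Lambda_-$ are $3$-good at $E$ for all large $n$, and \eqref{eq:poisson} with $x=\pm n$ gives
\begin{equation*}
\limsup_{|n|\uparrow\infty}\frac1{|n|}\log|\psi_n|\le-(1-3\delta)L_*\le-\frac{1-3\delta}{1+\delta/30}\,L(E)\,.
\end{equation*}
Letting $\delta\downarrow0$, the limit superior is at most $-L(E)<0$. In particular $E$ is an eigenvalue. By the Schnol--Berezanskii theorem \cite{Ber68}, the spectral measures of $H$ are carried by the energies that admit a non-zero polynomially bounded solution. Hence the spectrum is pure point.

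For the matching lower bound, note that $\|(\psi_{n+1},\psi_n)\|\ge\|(\psi_1,\psi_0)\|/\|A_{[1,n]}\|$ for $n\ge1$. Submultiplicativity, averaged over tilings as in Lemma~\ref{lem:reg}, gives almost surely
\begin{equation*}
\log\|A_{[1,n]}\|\le\frac1m\sum_{x=1}^n\log\|A_{[x+1,x+m]}\|+O(m\log n)\,.
\end{equation*}
Birkhoff's theorem in $C(J)$ then shows that, almost surely, $\limsup_nn^{-1}\log\|A_{[1,n]}\|\le L_m(E)$ for all $m$ and all $E\in J$. Taking the infimum over $m$ we recover the Craig--Simon bound $L(E)$ \cite{CS83}, which gives the required lower bound. Negative $n$ are treated in the same way.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:dyn}]
Take $\delta=1/5$. By a finite covering we may assume that $J$ is $\delta$-small. Suppose that $\mathcal A_n$ occurs and that $n$ is large. As in \cite{GK01}, we split the eigenvalues in $J$ according to which box is good. If $\Lambda_0$ is $3$-good at $E$, we apply \eqref{eq:poisson} to $\psi^E_0$. Otherwise we apply it to $\psi^E_{\pm n}$ in $\Lambda_\pm$. In both cases the exponential factor is at most $\ee^{-L_*n/10}$. By the Cauchy--Schwarz and Bessel inequalities, $\sum_E|\psi^E_x||\psi^E_y|\le1$ for all $x,y\in\Z$. Therefore
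\begin{equation*}
Q_J(\pm n)\le4\,\ee^{-L_*n/10}\quad\text{on }\mathcal A_n\,,
\end{equation*}
which proves part (i). Since $Q_J\le1$, Lemmas~\ref{lem:reg} and~\ref{lem:twobox} also give, for large $n$,
\begin{equation*}
\bbE\big[Q_J(\pm n)\big]\le4\,\ee^{-L_*n/10}+\ee^{-n^{1/101}}+2\,\ee^{-cn/\|\Gamma_{6n+1}\|}\,.
\end{equation*}
Part (ii) follows with any $b<\min\{a,1/101\}$.
\end{proof}

\end{document}
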